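# Counting the primes $a^2+b^4$ with a power saving

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction and statement of results
2. Notation and quoted results
3. Two sums of the Möbius function
4. The dispersion: Counting lattice points
5. The dispersion: Main term
6. Dilating the outer variable
7. Proof of main theorem
8. An exact formula for squares
9. Sextic characters: Poisson summation
10. The cubic theta function with an angular character
11. The zero-free half-plane

## 1. Introduction and statement of results

The primes $a^2+b^2$ are norms of Gaussian primes, and the zeros of $L$-functions decide how accurately they can be counted. If $b$ is required to be a square, only about $x^{3/4}$ integers up to $x$ remain, and the count is much less precise. Put

$$\Psi(x)=\sum\sum_{a^2+b^4\le x}\Lambda(a^2+b^4),\qquad \kappa=\int_0^1(1-t^4)^{1/2}\,dt,$$

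with $a,b$ positive integers. Friedlander and Iwaniec [FI] proved that

$$\Psi(x)=\frac{4\kappa}{\pi}x^{3/4}\Big\{1+O\Big(\frac{\log\log x}{\log x}\Big)\Big\},\tag{1.1}$$

with an ineffective implied constant.

Their method has since been carried to $a^2+p^4$ by Heath-Brown and Li [HL], to other quadratic forms by Xiao [Xi], and, for a lower bound, to $a^2+(b^2+1)^2$ by Merikoski [M1]. When the second coordinate lies in a much denser set than the squares, Fouvry and Iwaniec [FoI] and Merikoski [M2] save any power of $\log x$. We know of no improvement in the literature of the error term in (1.1) itself. In this paper we save a power of $x$, unconditionally.

THEOREM 1. *For $x\ge2$,*

$$\Psi(x)=\frac{4\kappa}{\pi}x^{3/4}+O\big(x^{\frac34-\frac1{1000}}\big).\tag{1.2}$$

*The implied constant is absolute and effective.*

COROLLARY. *Fix $\theta>0.999$. For all large $x$ the interval $(x,x+x^\theta]$ contains primes $a^2+b^4$, and the expected asymptotic formula holds there.*

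The exponent has not been optimized. Under the Riemann hypothesis a different and very short argument, with no bilinear forms, gives much more.

THEOREM 2. *Assume the Riemann hypothesis for all Hecke $L$-functions of $\mathbb Q(i)$. Then, for every $\varepsilon>0$, the error term in* (1.2) *is $O(x^{5/8+\varepsilon})$, and there are infinitely many primes $p=a^2+b^4$ with $0<b<p^\varepsilon$.*

Square-root cancellation would give the error term $O(x^{3/8+\varepsilon})$. We do not reach this, even conditionally.

Two obstacles separate (1.1) from (1.2). The first is that the bilinear estimate of [FI] stops just short of $x^{1/2}$, so that products of two nearly equal primes can only be bounded by a sieve. We pass beyond $x^{1/2}$ by using the fact that squares remain squares when multiplied by $j^2$. The inner sum of the bilinear form therefore recurs many times in a longer mean square, while the error in the lattice point problem does not grow with the length. Repetition of this kind is used for other purposes in [FI, §13] and [OA2].

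Sections 4 and 5 treat the mean square. They follow [FI], but keep power savings and drop the co-primality conditions. The dilation is made in Section 6. After that, Vaughan's identity replaces the asymptotic sieve. Theorem 2 is proved independently in Section 8.

The second obstacle is the possibility of zeros near $\operatorname{Re}s=1$. A zero-free half-plane was recently established by OpenAI [OA1], [OA2] for Hecke characters of finite order over $\mathbb Q(\sqrt{-3})$. It was extended to all number fields by Cureton and Thorner [CT] and by Liu [Li]. Our problem also involves the angular characters $(z/|z|)^\ell$, which those theorems do not cover; see [Cr, §7]. We therefore prove what we need in Sections 9–11. The method there is that of [OA2], run over $\mathbb Q(\zeta_{12})$ as in [CT] and [Li]. We add the angular characters, by Patterson's device of differentiating the theta function [Pa], and we arrange the recursion as in Heath-Brown [HB2].

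## 2. Notation and quoted results

We write $A\lessapprox B$ if $|A|\ll_\varepsilon Z^\varepsilon B$ for every $\varepsilon>0$, where $Z\ge2$ bounds the size parameters of the statement.

A Gaussian integer $z=r+is$ is *primitive* if $(r,s)=1$. It is *primary* if $z\equiv1\pmod{2(1+i)}$, and then $r$ is odd and $s$ is even. At Gaussian integers, $\mu$ and $\Lambda$ denote the functions on ideals. We put $\langle w,z\rangle=\operatorname{Im}\bar wz$. A *polar box* is the intersection of an annulus with a sector. In a Jacobi symbol $(\frac td)$ the lower entry is replaced by the odd part of $|d|$.

**Congruence sums.** Let $\mathfrak z(b)$ be the number of $c\in\mathbb Z$ with $c^2=b$, and let $\rho(b;d)$ be the number of roots of $\alpha^2+b^2\equiv0\pmod d$. With $a,b\in\mathbb Z$, put

$$a_n=\sum_{a^2+b^2=n}\mathfrak z(b),\qquad A_d(x)=\sum_{n\le x,\ d\mid n}a_n,\qquad M_d(x)=\frac1d\sum_{0<a^2+b^2\le x}\mathfrak z(b)\rho(b;d).$$

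Let $g$ be multiplicative with $1-g(p)=(1-1/p)(1-\chi_4(p)/p)$. By [FI, (3.18), Lemma 3.1, Proposition 3.5],

$$A_1(x)=4\kappa x^{3/4}+O(x^{1/2}),\tag{2.1}$$

$$\sum_{d\le D}|A_d(x)-M_d(x)|+\sum_{d\le D}\mu^2(d)|A_d(y)-g(d)A_1(y)|\lessapprox D^{1/4}x^{9/16}\qquad(y\le x).\tag{2.2}$$

**A quadratic congruence.** Let $8\mid\Delta\ne0$, $t\equiv1\pmod 8$ and $(t,\Delta)=1$. For $h\in\mathbb Z^2$ put

$$\mathcal G(h)=\sum_{\substack{c_1,c_2\ (\mathrm{mod}\ \Delta)\\ c_2^2\equiv tc_1^2}}e\Big(\frac{h_1c_1+h_2c_2}{|\Delta|}\Big).$$

The computations in [FI, Lemmas 8.1 and 8.2], which use only this congruence, give

$$\mathcal G(h)\lessapprox(h_1^2-th_2^2,\Delta),\qquad \mathcal G(0)=|\Delta|\sum_{d\mid\Delta,\ 2\mid d}\frac{2\varphi(d)}d\Big(\frac td\Big).\tag{2.3}$$

**Jacobi-twisted sums.** Let $D,R,S\ge1$, and let $\alpha_{rs}$ be supported on $R<r<2R$, $S<s<2S$, $(r,2s)=1$. By [FI, Proposition 14.1],

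$$\sum_{D<d\le2D}\sum_{a\ (\mathrm{mod}\ d)}\Big|\sum_{\bar rs\equiv a\ (d)}\alpha_{rs}\Big(\frac rd\Big)\Big|^2\lessapprox\Big(D+\frac{RS}{D^{1/2}}+D^{\frac13}(RS)^{\frac23}+(R+S)^{\frac1{12}}(RS)^{\frac{11}{12}}\Big)\|\alpha\|^2.\tag{2.4}$$

**The Jacobi–Kubota symbol.** For primary $z=r+is$ put $[z]=i^{(r-1)/2}(\frac s{|r|})$. This vanishes unless $z$ is primitive. For $w$ primary and primitive, [FI, Lemma 20.1] gives

$$[wz]=\pm[w][z]\,(z/\bar w)_2.\tag{2.5}$$

Here $(\cdot/\cdot)_2$ is the quadratic residue symbol, and the sign depends only on the quadrants of $w,z,wz$.

Let $\psi(z)=\chi(z)(z/|z|)^\ell$, where $\chi$ is a character of $(\mathbb Z[i]/q)^*$ and $4\mid q\in\mathbb N$. Put $\mathfrak f=q(|\ell|+1)$. For $w$ primary and a polar box $\mathfrak B$ in $|z|^2\le N$, [FI, Proposition 22.1] gives

$$\sum_{z\in\mathfrak B,\ z\text{ primary}}\psi(z)[wz]\lessapprox\mathfrak f|w|N^{3/4}.\tag{2.6}$$

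**The quadratic large sieve.** In $\mathbb Q(i)$ or $\mathbb Q(\zeta_{12})$, let $a,b$ run over chosen generators of the squarefree ideals prime to $6$. After a splitting into residue classes to a fixed modulus, [GL, Theorem 1.1] gives

$$\sum_{Na\le A}\Big|\sum_{Nb\le B}\lambda_b\,(b/a)_2\Big|^2\lessapprox(A+B)\sum_b|\lambda_b|^2.\tag{2.7}$$

One more result, the existence of the cubic theta function, is quoted in Section 10.

## 3. Two sums of the Möbius function

The proof of the following proposition is postponed to Sections 9–11.

PROPOSITION 3.1. *If $\psi$ is a unitary Hecke character of $\mathbb Q(i)$, of any modulus and any frequency, then $L(s,\psi)\ne0$ for $\operatorname{Re}s>11/12$.*

The Borel–Carathéodory and three circles theorems then give, uniformly and effectively,

$$L(s,\psi)^{-1}\ll_\varepsilon(\mathfrak f|s|)^\varepsilon\qquad(\operatorname{Re}s\ge11/12+\varepsilon).\tag{3.1}$$

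LEMMA 3.2. *Let $\psi,\mathfrak f,\mathfrak B$ be as in* (2.6), *and let $v$ be primary and primitive. With $z$ running over primary numbers,*

$$\sum_{z\in\mathfrak B,\ z\text{ primitive}}\mu(z)\psi(z)\lessapprox N^{11/12},\tag{3.2}$$

$$\sum_{vz\in\mathfrak B}\mu(z)\psi(z)[vz]\lessapprox\mathfrak f^{2/5}N^{9/10}.\tag{3.3}$$

*Proof.* The Dirichlet series of $\mu\psi$ over primitive primary $z$ is $L(s,\psi)^{-1}$ times an Euler product which is bounded in $\operatorname{Re}s\ge11/12$. So (3.2) follows from (3.1), Perron's formula and the Fourier expansion of the sector.

For (3.3) put $y=N^{1/5}\mathfrak f^{-4/5}$. We may assume $y\ge1$. Use the identity

$$\mu=2\mu_{\le y}-\mu_{\le y}*\mu_{\le y}*1+\mu_{>y}*\mu_{>y}*1,$$

where the subscripts restrict the norm. The first term contributes $O(y)$. In the second term, let $w$ be the product of the two Möbius variables. By (2.6), the part with $|w|^2\le y$ contributes

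$$\lessapprox\sum_{|w|^2\le y}\mathfrak f|vw|\big(N/|vw|^2\big)^{3/4}\ll\mathfrak fy^{3/4}N^{3/4}.$$

The rest splits into $\lessapprox1$ bilinear forms in $[vwz]$ with coefficients $\lessapprox1$. In each of them $|w|^2\le A$ and $|z|^2\le B$, where $AB\ll N$ and $A,B\ll N/y$.

Apply (2.5) twice. The conditions on $|wz|$ and $\arg wz$ are removed by Fourier analysis at a logarithmic cost, which leaves the kernel $(z/\bar w)_2$. Fix the square parts of $w$ and $z$, apply (2.7), and sum over the square parts. The result is

$$\lessapprox(AB)^{1/2}(A+B)^{1/2}\ll Ny^{-1/2}.$$

With our choice of $y$, both bounds equal the right side of (3.3). □

## 4. The dispersion: Counting lattice points

In Sections 4–6 we take

$$\beta_z=\mu(z)|z|^{i\tau}\tag{4.1}$$

on the primitive $z$ that are prime to an integer $k$, lie in a fixed primary class modulo $8$, have real part of a fixed sign, and have $|z|^2$ in a subinterval of $(N,2N]$. Elsewhere $\beta_z=0$. We assume $1\le k\le N^{1/200}$ and $|\tau|\le N^{1/200}$. Put

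$$S(w)=\sum_z\beta_z\,\mathfrak z(\langle w,z\rangle),\qquad \mathcal D(M)=\sum_{0<|w|^2\le M}|S(w)|^2.$$

Let $z_1\ne z_2$ be in the support of $\beta$. Write $\alpha=\arg(z_2/z_1)$ and $\Delta=\langle z_1,z_2\rangle=|z_1z_2|\sin\alpha$. Then $0<|\Delta|\le2N$ and $8\mid\Delta$.

Choose $z^*$ with $\langle z_1,z^*\rangle=1$. Then $z_2=tz_1+\Delta z^*$ with $t\in\mathbb Z$. Hence

$$z_2\equiv tz_1\pmod\Delta,\qquad(t,\Delta)=1,\qquad t\equiv1\pmod8.$$

Define

$$\mathcal K(\alpha)=\int_0^\infty(u^2-2u\cos\alpha+1)^{-1/2}u^{-1/2}\,du.$$

We have $\mathcal K\ll\log(2/|\sin\alpha|)$, and $\mathcal K^{(j)}\ll_j|\sin\alpha|^{-j}$ for $j\ge1$. Finally put

$$T=\sum_{z_1\ne z_2}\beta_{z_1}\bar\beta_{z_2}\Big(\frac N{|z_1z_2|}\Big)^{1/2}\mathcal K(\alpha)\sum_{d\mid\Delta,\ 2\mid d}\frac{2\varphi(d)}d\Big(\frac td\Big).\tag{4.2}$$

LEMMA 4.1. *For $M\ge N$,*

$$\mathcal D(M)\lessapprox(MN)^{3/4}+N^2+(M/N)^{1/2}|T|.$$

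*Proof.* Put $C=(MN)^{1/4}$. Majorize the range of $w$ by $f(|w|^2/M)$, where $f\ge0$ is smooth and compactly supported, and open the square.

For given primitive $z$ and given $\langle w,z\rangle$ there are $O(\sqrt{M/N})$ choices of $w$. So the terms $z_1=z_2$ contribute $\ll NC\sqrt{M/N}=(MN)^{3/4}$.

Let $z_1\ne z_2$. The equations $\langle w,z_j\rangle=c_j^2$ say that $\Delta w=c_2^2z_1-c_1^2z_2$. This $w$ is integral exactly when $c_2^2\equiv tc_1^2\pmod\Delta$. By Poisson's formula the sum over $w$ equals

$$\Delta^{-2}\sum_{h\in\mathbb Z^2}\mathcal G(h)\hat F(h/|\Delta|),\qquad F(c_1,c_2)=f\Big(\frac{|c_2^2z_1-c_1^2z_2|^2}{\Delta^2M}\Big).$$

The substitution $c_1^2|z_2|=y$, $c_2^2|z_1|=uy$ gives

$$\hat F(0)=|\Delta|M^{1/2}|z_1z_2|^{-1/2}\mathcal K(\alpha)\int_0^\infty f(y^2)\,dy.$$

By (2.3), the frequency $h=0$ therefore contributes a constant times $(M/N)^{1/2}T$.

The same computation shows that the support of $F$ has area $\lessapprox|\Delta|C^2/N$. On that support $c_1,c_2\ll C$, so the derivatives of $F$ of order $j$ are $\ll(N/C|\Delta|)^j$. Hence the frequencies $h\ne0$ contribute

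$$\lessapprox\frac{C^2}N\sum_{h\ne0}\Big(1+\frac{|h|C}N\Big)^{-3}\sum_{z_1\ne z_2}\frac{(h_1^2-th_2^2,\Delta)}{|\Delta|}.\tag{4.3}$$

Fix $h\ne0$, and write $z_j=r_j+is_j$ and $l=(h_1^2-th_2^2,\Delta)$. Then $l$ divides the nonzero number $h_1^2z_1-h_2^2z_2$. Suppose its real part is nonzero; the other case is symmetric.

Given $r_1,r_2$, there are $O((N|h|)^\varepsilon)$ choices of $l$. For each of them, the sum of $l/|\Delta|$ over the multiples $\Delta$ of $l$ is $O(\log 2N)$. Given also $\Delta$, the number of pairs $s_1,s_2$ is $\ll\sqrt N\,(r_1,r_2)/\max(|r_1|,|r_2|)$. Summing over $r_1,r_2$, we find that the inner sum in (4.3) is $\ll N(N|h|)^\varepsilon$. So (4.3) is $\lessapprox N^2$. □

It will matter that the term $N^2$ does not depend on $M$.

## 5. The dispersion: Main term

From here to the end of Section 7, put $\eta=1/45$.

PROPOSITION 5.1. *We have $T\lessapprox N^{2-\eta}$.*

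As in [FI], small, medium and large divisors $d$ are treated differently.

For primitive $z_1,z_2$, the condition $q\mid\langle z_1,z_2\rangle$ means that $z_2\equiv tz_1\pmod q$ for a unique $t\in(\mathbb Z/q)^*$. Let $\lambda,\lambda'$ be sequences supported on primary primitive numbers with $1<|z|^2\le2N$. For a real Dirichlet character $\chi$ modulo $q$ put

$$E(q,\chi)=\sum_{q\mid\langle z_1,z_2\rangle}\lambda_{z_1}\bar\lambda'_{z_2}\chi(t).$$

LEMMA 5.2. *Suppose that $|\sum_z\lambda_{vz}\psi(z)|\le Y$ for every primary primitive $v\mid q$ and every character $\psi$ of $(\mathbb Z[i]/(q/v))^*$, and likewise for $\lambda'$. Then $E(q,\chi)\lessapprox Y^2$.*

*Proof.* Group the pairs according to $v=(z_1,q)=(z_2,q)$. Detect $z_2/v\equiv tz_1/v\pmod{q/v}$ by the characters $\psi$, of which there are $\Phi$, say. The product of the two character sums then has the weight $\Phi^{-1}\sum_t\chi(t)\psi(t)$, which is nonnegative.

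The sum of these weights is the sum of $\chi(t)$ over $t\equiv1\pmod{q/v}$. Since $v$ is primitive, only $t\equiv1\pmod q$ occurs. So each $v$ contributes at most $Y^2$. □

For the next two lemmas, let $d\mid\langle z_1,z_2\rangle$. Write $e=(r_1,d)=(r_2,d)$ and $r_j=er_j'$. Then $t\equiv s_2/s_1\pmod e$ and $t\equiv r_2'/r_1'\pmod{d/e}$, so

$$\Big(\frac td\Big)=\Big(\frac{s_1s_2}e\Big)\Big(\frac{r_1'r_2'}{d/e}\Big).\tag{5.1}$$

LEMMA 5.3. *If $\lambda=\lambda'$, $|\lambda_z|\le1$ and $1\le D\le2N$, then*

$$\sum_{D<d\le2D}\big|E\big(d,(\tfrac{\cdot}{d})\big)\big|\lessapprox N^2\big(D^{-1/2}+(D/N)^{1/3}+N^{-1/24}\big).$$

*Proof.* By (5.1),

$$E\big(d,(\tfrac{\cdot}{d})\big)=\sum_{e\mid d,\ 2\nmid e}\ \sum_{a\ (\mathrm{mod}\ d/e)}\Big|\sum_{\bar rs\equiv a\ (d/e)}\lambda_{er+is}\Big(\frac se\Big)\Big(\frac r{d/e}\Big)\Big|^2.$$

The terms with $e>D$ contribute $O(N^2/D)$, and those with $|r|=1$ contribute $\lessapprox N^{3/2}$, both trivially. Split the rest by signs and into dyadic boxes. Apply (2.4) with $D/e$ in place of $D$, with $R\ll\sqrt N/e$, $S\ll\sqrt N$ and $\|\alpha\|^2\ll N/e$. Then sum over $e$. □

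The next lemma is [FI, Lemma 17.1] without the hypothesis $(z_1,z_2)=1$.

LEMMA 5.4. *For $z_1\ne z_2$ in the support of $\beta$ we have $(\frac t\Delta)=[z_1]\overline{[z_2]}$.*

*Proof.* The right side equals $(\frac{s_1}{|r_1|})(\frac{s_2}{|r_2|})$. Neither this nor $t$ changes if both $z_j$ change sign, so assume $r_1,r_2>0$.

Take $d=|\Delta|$ in (5.1), so that $e=(r_1,r_2)$. Since $r_1'\equiv r_2'\pmod8$, quadratic reciprocity gives

$$\Big(\frac{r_1'r_2'}{\Delta/e}\Big)=\Big(\frac{r_1's_2-r_2's_1}{r_1'r_2'}\Big)=\Big(\frac{-r_2's_1}{r_1'}\Big)\Big(\frac{r_1's_2}{r_2'}\Big)=\Big(\frac{s_1}{r_1'}\Big)\Big(\frac{s_2}{r_2'}\Big).$$

Multiplying by $(\frac{s_1s_2}e)$ gives the result. □

*Proof of Proposition* 5.1. Let $\omega$ be smooth, with $\omega=0$ on $[0,1]$ and $\omega=1$ on $[2,\infty)$. For given $z_1$ and $\Delta$ there are $O(1)$ choices of $z_2$. So inserting $\omega(N^\eta|\sin\alpha|)$ into (4.2) changes $T$ by $\lessapprox N^{2-\eta}$.

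For $0\le\operatorname{Re}s\le1$ and $j\ge1$, the $\ell$-th Fourier coefficient of $\mathcal K(\alpha)\omega(N^\eta|\sin\alpha|)|\sin\alpha|^s$ is

$$\ll_j(1+|s|)^j(\log2N)^2(1+|\ell|)^{-1}(1+|\ell|N^{-\eta})^{1-j}.\tag{5.2}$$

Thus, at a cost $\lessapprox1$, such a kernel can be replaced by $e^{i\ell\alpha}$ with $|\ell|\lessapprox N^\eta$.

Put $D=N^{1-3\eta}$, and split the sum over $d$ with the weights $1-\omega(d/D)$ and $\omega(d/D)$.

In the first part $d\le2D$, and the sequence is

$$\lambda_z=\beta_z(z/|z|)^{-\ell}(N/|z|^2)^{1/4}.$$

The range $d>N^{2\eta}$ contributes $\lessapprox N^{2-\eta}$ by Lemma 5.3.

For $d\le N^{2\eta}$ we use Lemma 5.2 with $q=d$. We have $\mu(vz)=\mu(v)\mu(z)$ if $(v,z)=1$, and $\mu(vz)=0$ otherwise. So the co-primality and congruence conditions on $z$ are expressed by $O(1)$ characters modulo $8qk$. By (3.2) and partial summation we may take $Y\lessapprox N^{11/12+1/200}$. These $d$ contribute $\lessapprox N^{2\eta+11/6+1/100}\le N^{2-\eta}$.

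In the second part write $d=|\Delta|/d'$, so that $d'\le2N^{3\eta}$. By Lemma 5.4,

$$\Big(\frac td\Big)=[z_1]\overline{[z_2]}\Big(\frac t{d'}\Big).$$

Also

$$1_{2\mid d}\,\frac{2\varphi(d)}d=\sum_{b\text{ odd},\ 2bd'\mid\Delta}\frac{\mu(b)}b.$$

The terms with $b>N^\eta$ contribute $\lessapprox N^{2-\eta}$ by the divisor bound.

Express $\omega(|\Delta|/d'D)$ as a Mellin integral of $(|z_1z_2\sin\alpha|/d'D)^s$ on $\operatorname{Re}s=\varepsilon$, and use (5.2). We arrive at the sums $E(2bd',(\frac{\cdot}{d'}))$, in which the sequences now carry the factor $[z]$.

Here $q=2bd'\ll N^{4\eta}$, so (3.3) is needed with $\mathfrak f\lessapprox N^{5\eta+1/200}$. After partial summation, Lemma 5.2 applies with $Y\lessapprox N^{9/10+2\eta+7/1000}$. The sum over $b$ and $d'$ is

$$\lessapprox N^{9/5+7\eta+14/1000}\le N^{2-\eta},$$

because $8/45+14/1000<1/5$. □

## 6. Dilating the outer variable

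Put $\delta=\eta/22=1/990$.

PROPOSITION 6.1. *If $x^{1/4+2\delta}\ll N\le x^{1/2+7\delta}$ and $M=x/N$, then*

$$M\,\mathcal D(M)\lessapprox x^{3/2-2\delta}.$$

*Proof.* For every positive integer $j$ we have $\mathfrak z(j^2b)=\mathfrak z(b)$, and therefore

$$S(j^2w)=S(w).$$

A nonzero Gaussian integer has $\lessapprox1$ representations as $j^2w$. Summing over $j\le P$ gives

$$\mathcal D(M)\lessapprox P^{-1}\mathcal D(MP^4)\qquad(P\ge1).$$

Suppose $MP^4\ge N$. Then Lemma 4.1 and Proposition 5.1 apply to the right side and yield

$$x^{-3/2}M\,\mathcal D(M)\lessapprox\frac{P^2x^{1/4}}N+\frac N{Px^{1/2}}+\frac P{N^\eta}.\tag{6.1}$$

Take $P=\max(1,Nx^{-1/2+2\delta})$, which satisfies $MP^4\ge N$. The first two terms in (6.1) are then $O(x^{-2\delta})$. So is the third when $P=1$, since $\eta/4>2\delta$. When $P>1$ the third term is at most $x^{-2\delta}$, because

$$(\tfrac12+7\delta)(1-\eta)\le\tfrac12-4\delta.\qquad\square$$

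## 7. Proof of main theorem

We prove Theorem 1, assuming Proposition 3.1. We have

$$\sum_{n\le x}a_n\Lambda(n)=4\Psi(x)+O(x^{1/2}\log x).$$

Put $U=x^{1/4+3\delta}$ and $V=x^{1/2-7\delta}$. By Vaughan's identity the left side is $S_1-S_2+S_3+O(x^{1/2})$, where

$$S_1=\sum_{d\le U}\mu(d)\sum_{n\le x,\ d\mid n}a_n\log\frac nd,\qquad S_2=\sum_{d\le U}\sum_{\ell\le V}\mu(d)\Lambda(\ell)A_{d\ell}(x),$$

$$S_3=\sum_{U<n\le x/V}\mu(n)\sum_{m\le x/n}c(m)a_{mn},\qquad c(m)=\sum_{\ell\mid m,\ \ell>V}\Lambda(\ell).$$

Since $UV=x^{3/4-4\delta}$, the remainders in (2.2) are $\lessapprox x^{3/4-\delta}$.

*The sum $S_1$.* The series $\sum\mu(d)g(d)d^{-s}$ equals $J(s)/\zeta_{\mathbb Q(i)}(1+s)$. Here $J$ is an Euler product, absolutely convergent for $\operatorname{Re}s>-1/2$, with $J(0)=1$. So (3.1) gives

$$\sum_{d\le U}\mu(d)g(d)\lessapprox U^{-1/12},\qquad \frac4\pi+\sum_{d\le U}\mu(d)g(d)\log d\lessapprox U^{-1/12}.$$

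By partial summation, (2.1) and (2.2), we get $S_1-16\kappa\pi^{-1}x^{3/4}\lessapprox x^{3/4-\delta}$.

*The sum $S_2$.* Replace $A_{d\ell}$ by $M_{d\ell}$, using (2.2). We have $\rho(b;p^j)\le2(b,p^{\lfloor j/2\rfloor})$ by [FI, (3.2)]. In particular the terms with $b=0$ contribute $\lessapprox x^{1/2}$.

For $b\ne0$ and $\ell=p^j$,

$$\sum_{d\le U}\mu(d)\frac{\rho(b;d\ell)}{d\ell}=\frac{\rho(b;p^j)}{p^j}m(U)-\frac{\rho(b;p^{j+1})}{p^{j+1}}m(U/p),$$

where $m(y)=\sum_{d\le y,\ p\nmid d}\mu(d)\rho(b;d)/d$. At primes not dividing $b$ the function $\rho(b;\cdot)$ equals $1+\chi_4$. Hence $m(y)\lessapprox y^{-1/12}$, as above. Summing over $\ell$, we obtain

$$S_2\lessapprox x^{3/4-\delta}+x^{3/4}U^{-1/12}\ll x^{3/4-\delta}.$$

*The sum $S_3$.* For an ideal $\mathfrak d$ let $n(\mathfrak d)$ be the least positive integer in it. One checks prime by prime that, for $\gamma\in\mathbb Z[i]$,

$$\mu(n)1_{n\mid|\gamma|^2}=\sum_{\mathfrak d\mid\gamma,\ n(\mathfrak d)=n}\mu(\mathfrak d).$$

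Therefore

$$S_3=\sum_{0<|\gamma|^2\le x}\mathfrak z(\operatorname{Im}\gamma)\sum_{\substack{\mathfrak d\mid\gamma\\U<n(\mathfrak d)\le x/V}}\mu(\mathfrak d)\,c\big(|\gamma|^2/n(\mathfrak d)\big).$$

A squarefree $\mathfrak d$ is uniquely of the form $((1+i)^jkz)$. Here $j\in\{0,1\}$, the integer $k$ is positive, odd and squarefree, and $z$ is primary, primitive and prime to $k$. Then $n(\mathfrak d)=2^jk|z|^2$.

If $\gamma=a+ic^2$, then $k$ divides both $a$ and $c$. So the terms with $k>x^\delta$ contribute $\lessapprox x^{3/4-\delta}$.

For $k\le x^\delta$ write $\gamma=\bar wz$, so that $k\mid w$. The factor $c(|w|^2/2^jk)$ does not involve $z$. Split the range of $z$ as in Section 4, with $x^{1/4+2\delta}\ll N\le x^{1/2+7\delta}$, and keep the restriction $0<|w|^2\le M=x/N$.

Remove the condition $|wz|^2\le x$ by the formula

$$1_{n\le x}=\frac1\pi\int_{-x^\delta}^{x^\delta}n^{iu}\,\frac{\sin(u\log x)}u\,du+O\Big(\min\Big(1,\frac{x^{-\delta}}{|\log(x/n)|}\Big)\Big).$$

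By (2.1), the total error is $\lessapprox x^{3/4-\delta}$. The coefficients of $z$ now have the form (4.1). Cauchy's inequality and Proposition 6.1 give

$$S_3\lessapprox x^{3/4-\delta}+\max\sum_{k\le x^\delta}(M/k^2)^{1/2}\mathcal D(M)^{1/2}\lessapprox x^{3/4-\delta}.$$

Since $\delta>1/1000$, Theorem 1 follows. The corollary follows by subtraction. □

## 8. An exact formula for squares

Heath-Brown's square sieve [HB1] majorizes the squares by quadratic characters. For Theorem 2 we need an identity instead, with moduli up to about $\sqrt b$.

Let $\nu_q(b)$ be the number of roots of $y^2\equiv b\pmod q$. Put

$$R_q(b)=\sum_{d\mid q}\mu(q/d)\nu_d(b),\qquad V(y)=(\pi y^2-1)e^{-\pi y^2/4}.$$

LEMMA 8.1. *For every integer $b\ge1$,*

$$1_{b=\square}=b^{-1/2}\sum_{q\ge1}\sum_{j\ge1}R_q(b)\,V(qj^2/\sqrt b).\tag{8.1}$$

*Proof.* By Zagier [Za, Proposition 3], applied to the discriminant $4b$, the function

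$$\Xi(s)=(4b/\pi)^{s/2}\Gamma(s/2)\zeta(2s)\sum_qR_q(b)q^{-s}$$

satisfies $\Xi(s)=\Xi(1-s)$. It is entire unless $b$ is a square. In that case it has simple poles at $1$ and $0$, with residues $2\sqrt b$ and $-2\sqrt b$.

The function $(2s-1)\Xi(s)$ is odd under $s\mapsto1-s$. Hence

$$\frac1{2\pi i}\int_{(2)}(2s-1)\Xi(s)\,ds=2\sqrt b\cdot1_{b=\square}.$$

Now integrate term by term. □

LEMMA 8.2. *For $q>1$ and $(\gamma,q)=1$ we have $R_q(\operatorname{Im}\gamma)=\sum_\chi c_\chi\chi(\gamma)$, where $\chi$ runs over the nonprincipal characters of $(\mathbb Z[i]/q)^*$ and $\sum|c_\chi|\lessapprox q^{1/2}$.*

*Proof.* Among the units modulo $p^j$, the proportion with $\operatorname{Im}\gamma\equiv b$ depends only on whether $p\mid b$. So it is the same for $b=y$ and $b=y^2$. Thus $\nu_d(\operatorname{Im}\gamma)$ has mean $1$ for each $d\mid q$, and $R_q(\operatorname{Im}\gamma)$ has mean $0$.

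Next,

$$R_q(b)=\frac1q\sum_{(u,q)=1}\ \sum_{y\ (\mathrm{mod}\ q)}e\big(u(y^2-b)/q\big).$$

The Gauss sums here are at most $\sqrt{2q}$ in modulus. So the mean square of $R_q$ is at most $2$, and $\sum|c_\chi|^2\lessapprox1$.

Finally, $R_q(t^2b)=R_q(b)$ for $(t,q)=1$. So $c_\chi=0$ unless $\chi$ is trivial on the squares of $(\mathbb Z/q)^*$, and there are $\lessapprox q$ such characters. Apply Cauchy's inequality. □

*Proof of Theorem* 2. Let $\frac12\le B\le\sqrt x$. Let $F$ be supported on $[B,2B]$, with $F^{(j)}\ll B^{-j}$. In the expansion $F(r\sin\phi)=\sum F_\ell(r)e^{i\ell\phi}$ we have

$$|F_\ell(r)|+r|F_\ell'(r)|\ll\frac Br\Big(1+\frac{|\ell|B}r\Big)^{-2}.$$

The Riemann hypothesis and partial summation therefore give, for $\chi$ modulo $q$,

$$\sum_{|\gamma|^2\le x}\Lambda(\gamma)\chi(\gamma)F(\operatorname{Im}\gamma)=1_{\chi=\chi_0}\frac4\pi\iint_{a^2+b^2\le x}F(b)\,da\,db+O\big(x^{1/2}(qx)^\varepsilon\big).\tag{8.2}$$

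Fix a smooth $f$ supported on $[1,2]$. Sum (8.1) against $\Lambda(\gamma)f(b/B)$, where $b=\operatorname{Im}\gamma$.

Since $\int_0^\infty V(y^2)\,dy=0$ and $V(0)=-1$, Poisson's formula shows that the terms $q=1$ in (8.1) add up to $\frac12b^{-1/2}+O(b^{-2})$. By Lemma 8.2 and (8.2), the terms $q>1$ contribute

$$\lessapprox x^{1/2}B^{-1/2}\sum_{q,j}q^{1/2}e^{-q^2j^4/10B}\ll x^{1/2}B^{1/4}.$$

This bound also covers the $\lessapprox1$ prime powers not prime to $q$. Hence

$$\sum_{\substack{a,c>0\\a^2+c^4\le x}}\Lambda(a^2+c^4)f(c^2/B)=\frac4\pi\iint_{\substack{a,c>0\\a^2+c^4\le x}}f(c^2/B)\,da\,dc+O(x^{1/2+\varepsilon}B^{1/4}).\tag{8.3}$$

A partition of unity gives the first assertion. For the second, take $B$ to be a small power of $x$ and compare (8.3) at $x$ and $2x$. The main terms differ by $\gg x^{1/2}B^{1/2}$. □

## 9. Sextic characters: Poisson summation

It remains to prove Proposition 3.1. The notation of the last three sections is independent of the earlier ones, except for $\lessapprox$.

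Let $F=\mathbb Q(\zeta_{12})$. Its ring of integers $\mathcal O$ is principal. Let $n\mapsto n^{(1)},n^{(2)}$ be the two embeddings that fix $\mathbb Q(i)$, so that $Nn=|n^{(1)}n^{(2)}|^2$. For $z\in\mathbb C^2$ and $\ell\in\mathbb Z^2$ put

$$e(z)=\exp\big(4\pi i\operatorname{Re}(z_1+z_2)\big),\qquad \xi_\ell(n)=\prod_{j=1}^2\big(n^{(j)}/|n^{(j)}|\big)^{\ell_j}.$$

Fix $\nu=\xi_{(k_0,k_0)}$ with $k_0\in\mathbb Z$. Fix a positive integer $m$ divisible by a high power of $6$. Implied constants may depend on $\nu$ and $m$. Let $U$ be the group generated by a power of $(2+\sqrt3)^6$ which is $\equiv1\pmod m$.

The variables $n,u,h$ run over the nonzero elements of $\mathcal O$ modulo $U$. Sums over divisors run over ideals prime to $m$, represented by generators chosen multiplicatively.

For $(n,m)=1$ let $\chi_n(u)=(u/n)_6$. All its powers vanish when $(u,n)\ne1$. We use the following consequences of the reciprocity law and of $-1=\zeta_{12}^6$.

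- For co-prime $n,n'$, the ratio $\chi_n(n')/\chi_{n'}(n)$ depends only on $n,n'$ modulo $m$. It equals $1$ if $n\equiv n'\pmod m$.
- If all prime factors of $s$ divide $m$, then $\chi_n(s)$ depends only on $n$ modulo $m$.

For squarefree $n$ put

$$\gamma_j(n)=(Nn)^{-1/2}\sum_{y\ (\mathrm{mod}\ n)}\chi_n(y)^je(y/n).$$

Then $\gamma_{-j}=\bar\gamma_j$, and for co-prime $n,n'$,

$$\gamma_j(nn')=\gamma_j(n)\gamma_j(n')\chi_n(n')^j\chi_{n'}(n)^j.\tag{9.1}$$

LEMMA 9.1. *Put $\xi=\xi_\ell$ with $\ell=(-k_0-1,-k_0+1)$. For squarefree $n$ in a fixed reduced class modulo $m$,*

$$\mu(n)\bar\nu(n)\overline{\gamma_1(n)}=\epsilon\,\xi(n)\gamma_2(n),\tag{9.2}$$

*where $\epsilon$ is a constant of modulus $1$.*

*Proof.* We use classical relations for Gauss sums over finite fields [BEW]. At a prime $p$, the duplication formula gives $\gamma_1\gamma_4=\bar\chi_p(4)\gamma_2\gamma_3$. Equivalently,

$$\gamma_1\gamma_2=\bar\chi_p(4)\gamma_3\gamma_2^3.$$

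The cubic Jacobi sum and the Hasse–Davenport lifting relation give $\gamma_2(p)^3=-\pi/|\pi|$. Here $\pi\equiv1\pmod3$ generates the norm of $(p)$ to $\mathbb Q(\sqrt{-3})$, so it is an associate of $p^{(1)}\overline{p^{(2)}}$.

By (9.1) both relations extend to squarefree $n$. Thus $\gamma_1(n)\gamma_2(n)$ equals $\mu(n)\xi_{(1,-1)}(n)\bar\chi_n(4)\gamma_3(n)$ times a root of unity determined by $n$ modulo $3$. Finally, the quadratic Gauss sum $\gamma_3(n)$ depends only on $n$ modulo $m$, by Hecke's reciprocity formula [He, Ch. VIII]. □

Note that $\ell\ne(0,0)$ for every $k_0$.

For a reduced class $r$ modulo $m$, a smooth $W$ supported on $[1,2]$, and $X\ge\frac12$, put

$$A_u(X)=X^{-1/2}\sum_{n\equiv r}\mu(n)\nu(n)\chi_n(u)W(Nn/X),$$

$$B_h(X)=X^{-1/2}\sum_{n\equiv r}\mu^2(n)\gamma_2(n)\xi(n)\chi_n(h)W(Nn/X).$$

Every mean square bound below is asserted for all $r$ and $W$. Its implied constant depends on $W$ only through a factor $\|W\|_{C^j}^2$, with $j=j(\varepsilon)$.

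LEMMA 9.2. *Let $|a(n)|\le1$ be supported on squarefree $n\equiv r\pmod m$, and let $H\ge1$. Then*

$$\frac1L\sum_{Nu\le H}\Big|\sum_na(n)\chi_n(u)W\Big(\frac{Nn}L\Big)\Big|^2\lessapprox H+\frac HL\sum_{g,f}\sum_{e\mid g}\frac1{N(ef)}\sum_{Nh\le K}\int|C_s|^2\,d\varpi(s),$$

*where $X=L/N(gf)\ge\frac12$, $K=Z^\varepsilon L^2Ne/(H\,Ng^2)$, and*

$$C_s=X^{-1/2}\sum_na(gfn)\gamma_1(n)\chi_n(ef^2)\bar\chi_n(h)W_s(Nn/X).$$

*Here $W_s(y)=W(y)y^{s-1/2}$, and $\varpi$ is a fixed measure on $\operatorname{Re}s=\varepsilon$ with exponentially decaying density.*

*Proof.* Insert the weight $\exp(-Nu/H)$ and open the square. Write the two variables as $gn_1,gn_2$ with $(n_1,n_2)=1$. The terms in which $n_1,n_2$ are both units contribute $O(H)$.

In the other terms $n_1\equiv n_2\pmod m$. So $\chi=\chi_{n_1}\bar\chi_{n_2}$ is a primitive Hecke character of conductor $n_1n_2$, with root number $\gamma_1(n_1)\overline{\gamma_1(n_2)}$. Remove the condition $(u,g)=1$ by Möbius inversion over $e\mid g$. With $H'=H/Ne$, the functional equation of $L(s,\chi)$ gives

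$$\sum_u\chi(u)\exp(-Nu/H')=\frac{H'\gamma_1(n_1)\overline{\gamma_1(n_2)}}{N(n_1n_2)^{1/2}}\sum_h\bar\chi(h)\,w\Big(\frac{H'Nh}{N(n_1n_2)}\Big).$$

The Mellin transform of $w$ is $c_1c_2^s\,\Gamma(s)^2/\Gamma(1-s)$, with constants $c_1,c_2>0$.

The unit terms may be restored on the right side at a total cost $\lessapprox1$. The terms with $Nh>K$ are negligible. Separate the variables by Mellin inversion on $\operatorname{Re}s=\varepsilon$. Then remove the condition $(n_1,n_2)=1$ by Möbius inversion over $f$, and use (9.1) and Cauchy's inequality. □

Our bounds for $W_s$ grow polynomially in $s$. So from now on we suppress the integral over $s$ and write $W$ for $W_s$. Put

$$A_u^*(L)=\max_r\sup_{X\le L}|A_u(X)|.$$

LEMMA 9.3. *With $K$ as in Lemma* 9.2 *and $t=ef^2$,*

$$\sum_{Nu\le H}|A_u(L)|^2\lessapprox H+\frac HL\sum_{g,f}\sum_{e\mid g}\frac1{N(ef)}\sum_{Nh\le K}\big|B_{ht^5g^6}\big(L/N(gf)\big)\big|^2.\tag{9.3}$$

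*Conversely, for any $K\ge1$ and any $t,g$ prime to $m$,*

$$\sum_{Nh\le K}|B_{ht^5g^6}(X)|^2\lessapprox K+\frac KX\sum_{Nu\le Z^\varepsilon X^2/K}A^*_{ut}(X)^2.\tag{9.4}$$

*Proof.* For (9.3), take $a=\mu\nu$ in Lemma 9.2, conjugate $C_s$, and use (9.2).

For (9.4), take $a(n)=\mu(n)\bar\nu(n)\overline{\gamma_1(n)}\bar\chi_n(t)1_{(n,g)=1}$. Call the new variables in Lemma 9.2 $g',e',f',h'$. By (9.1) the Gauss sums cancel. Up to a constant of modulus at most $1$, the conjugate of the coefficient in $C_s$ is

$$\mu(n)\nu(n)\chi_n(ut)1_{(n,gf')=1},\qquad u=h'g'^2/e'.$$

We have $Nu\le Z^\varepsilon X^2/K$. Each $u$ arises $\lessapprox1$ times, since $g'\mid u$. Also $\sum1/Nf'\lessapprox1$. Finally, the identity

$$\mu(n)1_{(n,gf')=1}=\sum_{d\mid n,\ d\mid(gf')^\infty}\mu(n/d)$$

shows that $C_s\lessapprox A^*_{ut}(X)$. □

## 10. The cubic theta function with an angular character

The group $SL_2(\mathcal O)$ acts on the product of two hyperbolic three-spaces. We write its points as $P=(z,v)$, with $z\in\mathbb C^2$ and $v\in\mathbb R_{>0}^2$. We quote the following from Kubota [Ku] and Kazhdan and Patterson [KP].

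PROPOSITION 10.1. *For each reduced class $r$ modulo $m$ there are a power $M$ of $m$ and a function $\theta(P)$ with the following properties.*

(i) *If $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\equiv I\pmod M$, then $\theta(\gamma P)=(c/d)_3\,\theta(P)$. The symbol is $1$ if $c=0$.*

(ii) *For each $\sigma\in SL_2(\mathcal O)$,*

$$\theta(\sigma(z,v))=c_\sigma(v_1v_2)^{2/3}+\sum_{0\ne k\in M^{-2}\mathcal O}\tau_\sigma(k)e(kz)\prod_{j=1}^2v_jK_{1/3}(4\pi|k^{(j)}|v_j).$$

*Here $\tau_\sigma(k)\ll(N\mathfrak b)^{1/2}$, where $\mathfrak b^3$ is the largest cube dividing $M^2k$.*

(iii) *If $k=nb^3\equiv r\pmod m$, with $n,b\in\mathcal O$ and $n$ squarefree, then $\tau_I(k)=\gamma_2(n)(Nb)^{1/2}$. For all other $k$, $\tau_I(k)=0$.*

*Remarks.* This is the exceptional representation of the cubic cover of $GL_2$ [KP, §§II.1–II.2], written classically. Its Whittaker function is an Euler product. The factors at primes not dividing $m$ are computed in [KP, Theorem I.4.2], and they give the Gauss sums. At primes dividing $m$, the Whittaker functions are $O(|y|^{1/3})$ on the torus. They include every compactly supported locally constant function of $y$, which lets us select the class $r$. Over $\mathbb Q(\sqrt{-3})$ our normalization is the complex conjugate of Patterson's [Pa].

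Put

$$T_h(X)=X^{-1/2}\sum_{k\ \mathrm{mod}\ U}\tau_I(k)\xi(k)\chi_k(h)W(Nk/X).$$

LEMMA 10.2. *For $K,X\ge1$,*

$$\sum_{Nh\le K}|T_h(X)|^2\lessapprox K+K^2/X.$$

*Proof.* Write $h=h_1h_2$, where $h_1$ is the product of the primes $p\nmid m$ with $p\,\|\,h$. Put $H_2=Nh_2$. Since $\sum_{h_2}H_2^{-3/4}$ converges, it suffices to prove that for fixed $h_2$

$$\sum_{Nh_1\le K/H_2}|T_{h_1h_2}(X)|^2\lessapprox H_2^{-3/4}(K+K^2/X).\tag{10.1}$$

*Additive expansion.* By reciprocity, and by Gauss sums at each prime, we have for $k\equiv r\pmod m$

$$\chi_k(h)=\sum_c\rho_c\sum_{\substack{a\ (\mathrm{mod}\ c)\\(a,c)=1}}\bar\phi_c(a)e(ak/c),\qquad \phi_c=\prod_{p\mid c}\chi_p^{\operatorname{ord}_ph}.$$

Here $|\rho_c|\le(Nc)^{-1/2}$, and $c=h_1c_2$ with $c_2$ squarefree, prime to $m$, and $c_2^2\mid h_2$. In particular $Nc\le KH_2^{-1/2}$. We fix $c_2$ and the class of $h_1$ modulo $M$, at a cost $\lessapprox1$.

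*Change of cusp.* Choose $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathcal O)$ with $a\equiv d\equiv0\pmod{M^2}$. Choose also $\sigma=\left(\begin{smallmatrix}M&b_0\\c_0&d_0\end{smallmatrix}\right)\equiv\gamma\pmod M$, depending only on the class of $c$.

The bottom row $(C,D)$ of $\gamma\sigma^{-1}$ satisfies $c=MC+c_0D$ and $D=Md-b_0c\equiv1\pmod M$. By reciprocity,

$$(C/D)_3=(c/D)_3=(D/c)_3=\chi_c(Md)^2.$$

So (i) gives

$$\theta(z+a/c,v)=\chi_c(Md)^2\,\theta\big(\sigma(z'-d/c,v')\big),\tag{10.2}$$

where in each coordinate

$$z'=\frac{-\bar z}{c^2(|z|^2+v^2)},\qquad v'=\frac v{|c|^2(|z|^2+v^2)}.$$

Multiply (10.2) by $\bar\phi_c(a)=\phi_c(d)$ and sum over $a$. On the right side, $\tau_\sigma(k)$ acquires the Gauss sum

$$\sum_d\phi_c(d)\chi_c(d)^2e(-kd/c)=\epsilon\,(Nc)^{1/2}\chi_{h_1}(M^2k)^3\,\omega(k).\tag{10.3}$$

Here $|\epsilon|=1$, $\epsilon$ does not depend on $k$, and $\omega$ does not depend on $h_1$. The character at a prime $p\mid c_2$ is trivial only if $\operatorname{ord}_ph\equiv4\pmod6$. Hence $|\omega(k)|\le H_2^{1/8}$. As in [OA2], the point is that $\chi_{h_1}^3$ is quadratic.

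*The angular character.* In the $j$-th coordinate apply $\partial_z^{\ell_j}$ at $z=0$, or $\partial_{\bar z}^{-\ell_j}$ if $\ell_j<0$. A pure derivative at $0$ does not see $|z|^2$. So for $\ell_j\ge0$ the operator acts on the right side of (10.2) as $(-\bar c^2v^2)^{-\ell_j}\partial_{\bar z'}^{\ell_j}$, evaluated at $z'=0$, $v'=1/(|c|^2v)$. For $\ell_j<0$ the conjugate formula holds. Since $\ell\ne(0,0)$, both constant terms disappear.

By (i), the coefficients $\tau_\sigma$ are invariant under a subgroup of finite index in $U$. We may assume that it is $U$, since shrinking $U$ multiplies $T_h$ by a constant. Integrate against $\prod_jv_j^{2s+|\ell_j|-2}dv_j$ over $\mathbb R_{>0}^2/U$. The integrand decays rapidly at both ends. It follows that

$$\mathcal L(s)=\rho_c\sum_{k\ \mathrm{mod}\ U}\tau_I(k)\xi(k)(Nk)^{-s}\sum_a\bar\phi_c(a)e(ak/c)$$

is entire, and that for $\operatorname{Re}s\le-1$

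$$G(s)\mathcal L(s)=\epsilon'G(1-s)(Nc)^{1-2s}\sum_{k\ \mathrm{mod}\ U}\frac{\tau_\sigma(k)\bar\xi(k)\omega(k)\chi_{h_1}(M^2k)^3}{(Nk)^{1-s}}.$$

Here $|\epsilon'|\le1$ and

$$G(s)=(2\pi)^{-4s}\prod_{j=1}^2\Gamma\big(s+\tfrac12|\ell_j|+\tfrac16\big)\Gamma\big(s+\tfrac12|\ell_j|-\tfrac16\big).$$

By the Phragmén–Lindelöf principle, $\mathcal L$ has polynomial growth in vertical strips. Let $\hat W$ be the Mellin transform of $W$. The contribution of $c$ to $T_h(X)$ is then

$$\epsilon'\sum_k\frac{\tau_\sigma(k)\bar\xi(k)\omega(k)}{(Nk)^{1/2}}\chi_{h_1}(M^2k)^3\cdot\frac1{2\pi i}\int\hat W(\tfrac12-s)\frac{G(\frac12+s)}{G(\frac12-s)}\Big(\frac{XNk}{Nc^2}\Big)^{-s}ds,$$

where the integral may be taken on any line $\operatorname{Re}s\ge0$.

*The large sieve.* Moving the line to the right, we may discard the terms with $Nk>Z^\varepsilon K^2/(H_2X)$. For the others take $\operatorname{Re}s=0$, which separates $k$ from $h_1$.

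Factor $M^2k=k_1k_2$ in the same way as $h$. By (ii), the coefficient of $\chi_{h_1}(k_1)^3$ is

$$\ll H_2^{1/8}(Nk_1)^{-1/2}(N\mathfrak b/Nk_2)^{1/2},$$

where $\mathfrak b$ depends only on $k_2$. The sum over $k_2$ of the last factor is $\lessapprox1$, since its Euler factors are $1+O(1/Np)$. Minkowski's inequality and (2.7) now bound the left side of (10.1) by

$$\lessapprox H_2^{1/4}\Big(\frac K{H_2}+\frac{K^2}{H_2X}\Big).\qquad\square$$

## 11. The zero-free half-plane

Call $\lambda\ge1$ *admissible* if for all $H\ge1$ and $L\ge\frac12$

$$\sum_{Nu\le H}|A_u(L)|^2\lessapprox H+L^\lambda.\tag{11.1}$$

Then (11.1) also holds with $A_u^*$ in place of $A_u$. Indeed, $X\partial_XA_u(X)$ is a sum of the same type, and

$$\sup_{X\le L}|A_u(X)|^2\le\int_{1/2}^L\big(|A_u(X)|^2+|X\partial_XA_u(X)|^2\big)\frac{dX}X.$$

PROPOSITION 11.1. *The exponent $1$ is admissible.*

*Proof.* If $H>Z^\varepsilon L^2$, the sum over $h$ in (9.3) is empty. Since the left side of (11.1) increases with $H$, the exponent $2$ is admissible.

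Let $\lambda\le2$ be the infimum of the admissible exponents. It is itself admissible. Suppose that $\lambda>1$.

We first show that for all $K\ge1$ and all $X$,

$$\sum_{Nh\le K}|B_h(X)|^2\lessapprox K^{2-1/\lambda}.\tag{11.2}$$

Put $Y=K^{1/\lambda}$. By (9.4) with $t=g=1$, the left side is $\lessapprox K+X+KX^{\lambda-1}$. This proves (11.2) for $X\le Y$.

Displaying the class $r$, we have by Proposition 10.1(iii) and Möbius inversion

$$T_h(X;r)=\sum_b\frac{\xi(b)^3\chi_b(h)^3}{Nb}B_h\Big(\frac X{Nb^3};rb^{-3}\Big),$$

$$B_h(X;r)=\sum_b\frac{\mu(b)\xi(b)^3\chi_b(h)^3}{Nb}T_h\Big(\frac X{Nb^3};rb^{-3}\Big).$$

By the first formula and Minkowski's inequality, the mean square of $T_h(X)$ obeys the bound (11.2) for $X\le Y$. By Lemma 10.2 it also does so for $X\ge Y$. The second formula now gives (11.2) for all $X$.

Let $\vartheta>0$ be small, and put $\lambda'=(1-\vartheta)\lambda>1$. Suppose $L\ge1$ and $H\ge L^{\lambda'}$. We estimate the right side of (9.3).

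*Terms with $N(gf)>L^\vartheta$.* Apply (9.4) with $X=L/N(gf)\le L^{1-\vartheta}$. Its first term contributes

$$\lessapprox\sum_{g,f}\sum_{e\mid g}\frac L{Nf\,Ng^2}\lessapprox L.$$

In its second term we have

$$\frac H{LN(ef)}\cdot\frac KX=\frac{Z^\varepsilon}{Ng},\qquad N(uef^2)\lessapprox H.$$

Each value of $uef^2$ arises from $\lessapprox1$ triples $u,e,f$. So by (11.1) for $A^*$, the second term contributes

$$\lessapprox\sum_g\frac1{Ng}\big(H+L^{(1-\vartheta)\lambda}\big)\lessapprox H.$$

*Terms with $N(gf)\le L^\vartheta$.* Here $N(ht^5g^6)\lessapprox L^{2+11\vartheta}/H$. By (11.2) these terms contribute

$$\lessapprox HL^{\vartheta-1}\big(L^{2+11\vartheta}/H\big)^{2-1/\lambda}\le HL^{(2-\lambda)(2-1/\lambda)-1+26\vartheta}.$$

Now $(2-\lambda)(2-1/\lambda)-1=-2(\lambda-1)^2/\lambda<0$. So this is at most $H$ when $\vartheta$ is small enough.

Thus the left side of (11.1) is $\lessapprox H$ whenever $H\ge L^{\lambda'}$. By monotonicity in $H$, the exponent $\lambda'<\lambda$ is admissible. This is a contradiction. □

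*Proof of Proposition* 3.1. Take $H=L$ in (11.1), and keep only $u=p^6$ with $p$ prime and $\frac12L^{1/6}<Np\le L^{1/6}$. There are $\gg L^{1/6}/\log L$ such primes. For each of them $A_{p^6}(L)=A_1(L)+O(L^{1/3})$. Hence $A_1(L)\lessapprox L^{5/12}$, that is,

$$\sum_{n\equiv r}\mu(n)\nu(n)W(Nn/L)\lessapprox L^{11/12}.\tag{11.3}$$

Let $\psi$ be a unitary Hecke character of $\mathbb Q(i)$. After a vertical shift of $s$, we may assume that $\psi(z)=\chi(z)(z/|z|)^{k_0}$. Choose $m$ divisible by the modulus of $\chi$. Then $\psi(N_{F/\mathbb Q(i)}n)$ is $\nu(n)$ times a function of $n$ modulo $m$.

Sum (11.3) over the classes $r$ with these weights, and take the Mellin transform in $L$. This shows that $\hat W(s)/L_F(s,\psi\circ N_{F/\mathbb Q(i)})$ is holomorphic in $\operatorname{Re}s>11/12$. Since $W$ is arbitrary, this $L$-function has no zeros there.

Up to finitely many Euler factors it equals $L(s,\psi)L(s,\psi\psi_F)$, where $\psi_F$ is the quadratic character of $F/\mathbb Q(i)$. The second factor has no pole except possibly at $s=1$, and $L(1,\psi)\ne0$ is classical. So $L(s,\psi)\ne0$ for $\operatorname{Re}s>11/12$. □

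The implied constants in (11.3) depend on $\psi$, but the half-plane does not. Only the half-plane was used in (3.1), so the proof of Theorem 1 is complete.

## References

[BEW] B. Berndt, R. Evans and K. Williams, *Gauss and Jacobi Sums*, Wiley, 1998.

[Cr] *Criteria for the quasi-Riemann hypothesis for automorphic $L$-functions*, arXiv:2612.41354.

[CT] Cureton and Thorner, preprint, 2026; as reported in the introduction of [Li].

[FI] J. Friedlander and H. Iwaniec, The polynomial $X^2+Y^4$ captures its primes, *Ann. of Math.* **148** (1998), 945–1040.

[FoI] E. Fouvry and H. Iwaniec, Gaussian primes, *Acta Arith.* **79** (1997), 249–287.

[GL] L. Goldmakher and B. Louvel, A quadratic large sieve inequality over number fields, *Math. Proc. Cambridge Philos. Soc.* **154** (2013), 193–212.

[HB1] D. R. Heath-Brown, The square sieve and consecutive square-free numbers, *Math. Ann.* **266** (1984), 251–259.

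[HB2] D. R. Heath-Brown, A mean value estimate for real character sums, *Acta Arith.* **72** (1995), 235–275.

[HL] D. R. Heath-Brown and X. Li, Prime values of $a^2+p^4$, *Invent. Math.* **208** (2017), 441–499.

[He] E. Hecke, *Lectures on the Theory of Algebraic Numbers*, Springer, 1981.

[KP] D. Kazhdan and S. J. Patterson, Metaplectic forms, *Publ. Math. IHÉS* **59** (1984), 35–142; corrections, ibid. **62** (1985).

[Ku] T. Kubota, *On Automorphic Functions and the Reciprocity Law in a Number Field*, Kinokuniya, 1969.

[Li] B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

[M1] J. Merikoski, The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes, arXiv:2112.03617.

[M2] J. Merikoski, On Gaussian primes in sparse sets, *Compositio Math.* **161** (2025), 181–243.

[OA1] OpenAI, The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$, preprint, September 2026, github.com/openai/math.

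[OA2] OpenAI, The Quasi-Riemann Hypothesis (alternate 11/12 proof), preprint, October 2026, github.com/openai/math.

[Pa] S. J. Patterson, A cubic analogue of the theta series, *J. Reine Angew. Math.* **296** (1977), 125–161.

[Xi] S. Y. Xiao, Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic, arXiv:2111.04136.

[Za] D. Zagier, Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields, *Lecture Notes in Math.* **627**, Springer, 1977, 105–169.
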